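\documentclass[12pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb Z)}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fix}{\mathrm{Fix}}

\begin{document}

\title{Counting subgroups of braid groups via half twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\emph{Half twists} are the conjugates of the Artin generators of the braid group $B_n$. By studying how they act on finite sets, we determine the subgroup growth of $B_n$ for every $n\ge 10^5$. We prove that:
\begin{itemize}
\item the factorial growth rate of the number of finite index subgroups of $B_n$ is exactly $1/(n(n-1)(n-2))$;
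\item almost every finite index subgroup of $B_n$ is pulled back from the modular group by forgetting all strands but three.
\end{itemize}
Analogous statements, with four points in place of three strands, are obtained for the mapping class group of the sphere with $n$ marked points.
\end{abstract}

\section{Introduction}

A finitely generated group $G$ has a finite number $a_m(G)$ of subgroups of each index $m$, and the study of this sequence is the subject of \emph{subgroup growth} (\cite{LS}). If a finite index subgroup of $G$ maps onto a non-abelian free group, the growth is of factorial type. The basic problem is then to compute the \emph{growth rate}
$$\alpha(G)=\limsup_{m\to\infty}\frac{\log a_m(G)}{m\log m}.$$
It has been solved for free groups (\cite{Hall}), for the modular group and other free products (\cite{Newman}, \cite{Muller}), and for surface and Fuchsian groups (\cite{MP}, \cite{LiSh}). More recently, Baik, Petri and Raimbault solved it for right-angled Artin groups (\cite{BPR}).

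The braid groups $B_n$, $n\ge3$, have factorial subgroup growth too, since the pure braid group maps onto a free group of rank two. The group $B_3$ is a central extension of $\PSL$ and has rate $1/6$; precise asymptotics for it, as for all torus knot groups, are given in \cite{BP}. To our knowledge, the rate was not known for any $n\ge4$. The classical results on permutation representations of $B_n$, due to Artin (\cite{Artin}) and Lin (\cite{Lin}), concern degrees up to $2n$, whereas here $n$ is fixed and the degree tends to infinity.

In this paper we solve the problem for all sufficiently large $n$, by identifying the typical subgroup. The braids preserving a given set of three punctures form a subgroup of index $\binom n3$. Deleting the other strands maps this subgroup onto $B_3$, and hence onto $\PSL$. Let us call \emph{modular} the preimages in $B_n$ of the finite index subgroups of $\PSL$ under these maps.

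\begin{theorem}\label{main}
Let $n\ge10^5$ and $N=\binom n3$. There is a constant $C=C(n)$ such that, for every $m$, at most $C^m(m!)^{1/(12N)}$ subgroups of index $m$ of $B_n$ are not modular. Consequently,
$$a_{Nr}(B_n)\sim N\,a_r(\PSL)\qquad(r\to\infty),$$
and the proportion of modular subgroups among those of index at most $m$ tends to one.

In particular,
$$\alpha(B_n)=\frac1{n(n-1)(n-2)}.$$
\end{theorem}

Since the asymptotics of $a_r(\PSL)$ are known (Theorem \ref{newman}), this is an explicit asymptotic formula. Some restriction on $n$ is necessary, as the statement fails for $n=4,5,6$ (Example \ref{small}). We have not tried to optimize the bound, and we do not determine $\alpha(B_n)$ for $4\le n<10^5$.

The proof rests on an alternative which holds for finite $B_n$-sets of arbitrary size (Theorem \ref{orbits}). Either a point stabilizer contains all degree zero products of half twists with endpoints in a large set of punctures, or a family of commuting half twists has very few orbits. In the first case the stabilizer can be located algebraically. In the second case the action is determined by little information, because a permutation commuting with a group is known once it is known at one point of each orbit.

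This way of counting through centralizers is the one used in \cite{BPR}, and it parallels Gaboriau's computation of the cost of groups with commuting generators (\cite{Gab}). Families of commuting half twists were used to bound the order of finite quotients of $B_n$ in \cite{CKLP}, by means of the totally symmetric sets of Kordek and Margalit (\cite{KM}). What is needed here is a bound on a \emph{proportion} of points, independent of the size of the set. It is provided by Proposition \ref{halving}.

Section \ref{basic} collects the necessary background. Section \ref{twists} studies the subgroups generated by half twists and establishes the alternative. Section \ref{estimates} contains the counting argument and the proof of Theorem \ref{main}. Section \ref{sphere} carries the result over to the sphere with marked points.

\section{Basic notions on subgroup growth and braids}\label{basic}

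Groups act on the left, $G'$ is the commutator subgroup of $G$, and $\Fix(G)$ is the set of points fixed by all of $G$. The letter $C$ denotes a constant which may change from line to line. It may depend on the groups involved, but never on the index.

\begin{theorem}[\cite{Newman}]\label{newman}
As $r\to\infty$,
$$a_r(\PSL)\sim(12\pi e^{1/2})^{-1/2}\exp\Big(\frac r6\log r-\frac r6+r^{1/2}+r^{1/3}+\frac12\log r\Big).$$
In particular, $a_r(\PSL)=(r!)^{1/6}e^{O(r)}$.
\end{theorem}

Recall that $a_m(G)$ is the number of transitive actions of $G$ on $\{1,\dots,m\}$ divided by $(m-1)!$, and that
\begin{equation}\label{exp}
\sum_{m\ge0}\frac{|\mathrm{Hom}(G,\Sym(m))|}{m!}z^m=\exp\Big(\sum_{j\ge1}\frac{a_j(G)}jz^j\Big).
\end{equation}
The following estimates are standard (see \cite[Chapter 1]{LS}); we prove them in the form we need.

\begin{lemma}\label{count}
Let $G$ be a finitely generated group.
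\begin{itemize}
\item[(a)] If $G_0\le G$ has index $I$ and is generated by $d\ge1$ elements, then $G_0$ contains at most $m(m!)^{(d-1)/I}$ subgroups having index $m$ in $G$.
\item[(b)] If $G$ is polycyclic-by-finite, then $a_m(G)\le C^m$ and $|\mathrm{Hom}(G,\Sym(m))|\le C^mm!$.
\item[(c)] If $A$ is a polycyclic normal subgroup of $G$ with $G/A\cong\PSL$, then at most $C^m(m!)^{1/12}$ subgroups of index $m$ of $G$ do not contain $A$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), we may assume $m=Ir$. Then $a_r(G_0)\le r(r!)^{d-1}$ and $(r!)^I\le m!$.

Now let $G$ be $d$-generated, let $A$ be a finitely generated normal subgroup, and let $H$ have index $m$. Set $j=[A:A\cap H]$. The group $HA$ has index $m/j$, so it has a generating set $\{g_i\}$ with at most $dm/j$ elements, which we fix in terms of $HA$ alone. Each $H\cap g_iA$ is one of the $j$ left cosets of $A\cap H$ in $g_iA$. These cosets, together with $A\cap H$, generate $H$. Since $j^{dm/j}\le2^{dm}$, the number of subgroups $H$ with a given value of $j$ is at most
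\begin{equation}\label{ext}
a_{m/j}(G/A)\,a_j(A)\,2^{dm}.
\end{equation}
Induction along a subnormal series with cyclic or finite factors gives the first claim in (b), and the second follows from \eqref{exp}. In (c) we have $j\ge2$, so that $a_{m/j}(G/A)\le C^m(m!)^{1/12}$ by Theorem \ref{newman}. It remains to sum \eqref{ext} over $j$.
\end{proof}

We turn to braids, referring to \cite[Chapter 9]{FM} for background. Let $\sigma_1,\dots,\sigma_{n-1}$ be the Artin generators of $B_n$. We write $g\mapsto\bar g$ for the projection $B_n\to\Sym(n)$ and $P_n$ for its kernel. The group $B_n$ is generated by two elements, and $P_n$ by $\binom n2$ elements. The \emph{degree} is the homomorphism $B_n\to\Z$ sending each $\sigma_i$ to $1$; its kernel is $B_n'$. For $L\le B_n$, the subgroup of degree zero elements of $L$ is denoted by $L^0$.

\begin{definition}
A \emph{half twist} is a conjugate $\sigma$ of $\sigma_1$. Its \emph{endpoints} are the two elements of $\{1,\dots,n\}$ exchanged by $\bar\sigma$.
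\end{definition}

\begin{remark}\label{conj}
Half twists with the same endpoints are conjugate under $P_n$. Indeed, the centralizer of $\sigma_1$ contains $\sigma_1,\sigma_3,\dots,\sigma_{n-1}$, and so it maps onto the stabilizer of $\{1,2\}$ in $\Sym(n)$.

We will also use two instances of the change of coordinates principle. Any two subgroups generated by the same number of consecutive Artin generators are conjugate. Any subgroup generated by $u$ pairwise non-consecutive Artin generators is conjugate to the abelian group
$$T_u=\langle\sigma_1,\sigma_3,\dots,\sigma_{2u-1}\rangle.$$
\end{remark}

For $S\subseteq\{1,\dots,n\}$, let $B(S)=\{g\in B_n:\bar g(S)=S\}$ and $k=n-|S|$. Deleting the strands which start in $S$ gives a surjection $\varphi_S:B(S)\to B_k$. Its kernel $\Lambda_S$ is the braid group on $|S|$ strands of the disc with $k$ punctures.

Up to conjugation we may take $S=\{k+1,\dots,n\}$, and we then say that $S$ is \emph{in standard position}. In this case we put $l=|S|$ and
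$$s_i=\sigma_{k+i}\quad(1\le i<l),\qquad t_j=\sigma_k\cdots\sigma_{j+1}\,\sigma_j^2\,\sigma_{j+1}^{-1}\cdots\sigma_k^{-1}\quad(1\le j\le k).$$
For $p\le l$, we denote by $W_p=\langle s_1,\dots,s_{p-1}\rangle$ the corresponding copy of $B_p$.

\begin{proposition}[see \cite{Lam}]\label{mixed}
Let $S$ be in standard position, with $l\ge2$. Then $B(S)=\Lambda_S\rtimes\langle\sigma_1,\dots,\sigma_{k-1}\rangle$. The group $\Lambda_S$ is generated by the $s_i$ and the $t_j$, and each $t_j$ commutes with
$$s_i\ \ (i\ge2),\qquad s_1t_js_1,\qquad s_1t_hs_1^{-1}\ \ (h<j).$$
\end{proposition}

\begin{remark}\label{five}
Since $t_j=\sigma_j^{-1}t_{j+1}\sigma_j$ for $j<k$, the group $B(S)$ is generated by two braid groups together with $t_k$. Hence five elements suffice.
\end{remark}

\section{Subgroups arising from half twists}\label{twists}

\begin{definition}
For $S\subseteq\{1,\dots,n\}$, let $E_S$ be the subgroup of $B_n$ generated by all half twists with both endpoints in $S$.
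\end{definition}

Clearly $gE_Sg^{-1}=E_{\bar g(S)}$. In particular, $E_S$ and $E_S^0$ are normal subgroups of $B(S)$. The groups $E_S$ are instances of the braid twist groups for which Qiu and Zhou obtained finite presentations (\cite{QZ}). We only need generators, which we find directly. For $S$ in standard position with $l\ge4$, set
$$\tau_j=t_js_1t_j^{-1},\qquad \rho_j=\tau_js_3^{-1}\qquad(1\le j\le k).$$
Note that $s_3$ commutes with $\tau_j$ and $\rho_j$. Moreover, the relation $s_1t_js_1t_j=t_js_1t_js_1$ can be written as
\begin{equation}\label{inverse}
t_j^{-1}s_1t_j=s_1\tau_js_1^{-1}.
\end{equation}

\begin{proposition}\label{generators}
Let $S$ be in standard position, with $l\ge4$. Then
$$E_S^0=\langle W_l',\rho_1,\dots,\rho_k\rangle,$$
and $\Lambda_S/E_S^0$ is polycyclic.
\end{proposition}

\begin{proof}
Put $L=\langle W_l,\tau_1,\dots,\tau_k\rangle$. We first show that $L$ is normal in $\Lambda_S$. By the definition of $\tau_j$ and by \eqref{inverse},
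\begin{equation}\label{Wconj}
t_j^{\pm1}\,W_l\,t_j^{\mp1}\subseteq L.
\end{equation}
It remains to consider the conjugates of $\tau_h$ by $t_j^{\pm1}$. By Proposition \ref{mixed}, $t_h$ commutes with $s_1^\eta t_js_1^\theta$, where $(\eta,\theta)$ is $(1,1)$, $(1,-1)$ or $(-1,1)$ according as $j=h$, $j<h$ or $j>h$. Hence $t_h$ commutes with
$$v=s_2^\eta s_1^\eta\,t_j\,s_1^\theta s_2^\theta.$$
The braid relation gives $s_1s_2^\eta s_1^\eta=s_2^\eta s_1^\eta s_2$ and $s_2s_1^\theta s_2^\theta=s_1^\theta s_2^\theta s_1$. As $s_2$ commutes with $t_j$, it follows that $s_1$ commutes with $v$, too. Therefore $v$ commutes with $\tau_h$. On the other hand, \eqref{Wconj} shows that $v^{\pm1}\in Lt_j^{\pm1}$. So $t_j^{\pm1}\in Lv^{\pm1}$, and $t_j^{\pm1}\tau_ht_j^{\mp1}\in L$, as required. The same computation shows that $t_j$ and $t_h$ commute modulo $L$, so that $\Lambda_S/L$ is abelian.

All the given generators of $L$ are conjugate to $s_1$ in $\Lambda_S$, hence $L$ is the normal closure of $s_1$ in $\Lambda_S$. Since $\sigma_1,\dots,\sigma_{k-1}$ commute with $s_1$, the group $L$ is normal in $B(S)$, which contains $P_n$. Now $W_l$ contains a half twist with any prescribed endpoints in $S$. By Remark \ref{conj}, $L=E_S$.

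The group $R=\langle W_l',\rho_1,\dots,\rho_k\rangle$ lies in $E_S^0$ and is normalized by $s_3$. Thus $R\langle s_3\rangle$ is a group. It contains the generators of $L$, so it equals $E_S$, and therefore $R=E_S^0$. Finally, $E_S/E_S^0\cong\Z$, while $\Lambda_S/E_S$ is finitely generated and abelian.
\end{proof}

\begin{definition}
A subgroup $H\le B_n$ \emph{absorbs} the set $S$ if $E_S^0\subseteq H$.
\end{definition}

\begin{proposition}\label{union}
If $H$ absorbs $S_1$ and $S_2$, and $|S_1\cap S_2|\ge2$, then $H$ absorbs $S_1\cup S_2$.
\end{proposition}

\begin{proof}
The group $\langle E_{S_1},E_{S_2}\rangle$ maps onto $\Sym(S_1\cup S_2)$, so it contains a half twist with any prescribed endpoints in $S_1\cup S_2$. It is normalized by $P_n$, hence it equals $E_{S_1\cup S_2}$ by Remark \ref{conj}. Choose a half twist $\sigma$ with endpoints in $S_1\cap S_2$. It normalizes $R=\langle E_{S_1}^0,E_{S_2}^0\rangle$, and $R\langle\sigma\rangle=E_{S_1\cup S_2}$. Therefore $E^0_{S_1\cup S_2}=R\subseteq H$.
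\end{proof}

The next statement is the main step of the paper: a point fixed by $W_l'$ is almost always fixed by the much larger group $E_S^0$.

\begin{proposition}\label{halving}
Let $S$ be in standard position, with $l\ge4$. In every finite $B_n$-set $X$,
$$|\Fix(W_l')\setminus\Fix(E_S^0)|\le k\,2^{4-l}\,|X|.$$
\end{proposition}

\begin{proof}
Fix $j\in\{1,\dots,k\}$, write $t=t_j$ and $\rho=\rho_j$, and set
$$Z_p=\{x\in\Fix(W_p'):\rho x\ne x\}\qquad(4\le p\le l).$$
By Proposition \ref{generators}, it suffices to prove that $|Z_l|\le2^{4-l}|X|$. We will show that $|Z_p|\le|Z_{p-1}|/2$ for $p\ge5$.

Consider the Jucys--Murphy element
$$J=\beta\,t\,\gamma,\qquad\text{where }\beta=s_{p-1}\cdots s_1,\quad\gamma=s_1\cdots s_{p-1}.$$
It commutes with $t$, by Proposition \ref{mixed}. It also commutes with $s_i$ for $i\le p-2$, because $s_i\beta=\beta s_{i+1}$, $s_{i+1}t=ts_{i+1}$ and $s_{i+1}\gamma=\gamma s_i$. Since $p\ge5$, the element $J$ commutes with $W_{p-1}$ and with $\rho$, and so it preserves $Z_{p-1}$. Thus $Z_p$ and $JZ_p$ are two subsets of $Z_{p-1}$ of the same size. We claim that they are disjoint.

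Suppose that $x\in Z_p$ and $Jx\in Z_p$. The set $\Fix(W_p')$ is invariant under $W_p$, so it contains both $y=\gamma x$ and $ty=\beta^{-1}Jx$. In particular $s_1s_3^{-1}\in W_p'$ fixes $ty$. By \eqref{inverse}, the point $y$ is then fixed by
$$t^{-1}s_1s_3^{-1}t=s_1\rho s_1^{-1}.$$
Hence $\rho$ fixes $s_1^{-1}\gamma x$. Now $s_1^{-1}\gamma$ and $s_3^{p-2}$ are elements of $W_p$ with the same degree, so that $s_1^{-1}\gamma x=s_3^{p-2}x$. As $\rho$ commutes with $s_3$, it fixes $x$. This contradicts $x\in Z_p$.
\end{proof}

We can now prove the alternative announced in the Introduction.

\begin{theorem}\label{orbits}
Let $l\ge5$ be odd, let $q\ge1$ satisfy $ql\le n$, and put $u=q(l-1)/2$. Let $H$ be a subgroup of index $m$ of $B_n$ which absorbs no set of cardinality $l$. Then the number of orbits of $T_u$ on $X=B_n/H$ is at most
$$\Big((3/4)^{q/2}+16\,q\,n\,2^{-l}\Big)\,m.$$
\end{theorem}

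\begin{proof}
For $1\le i\le q$, let $G_i=\langle\sigma_{(i-1)l+1},\dots,\sigma_{il-1}\rangle$. These are $q$ commuting copies of $B_l$. By hypothesis, no point of $X$ is fixed by a group $E_S^0$ with $|S|=l$. Hence, by Proposition \ref{halving} and Remark \ref{conj}, the set $Y=\bigcup_i\Fix(G_i')$ satisfies
\begin{equation}\label{Y}
|Y|\le16\,q\,n\,2^{-l}\,m.
\end{equation}

Split the $l-1$ Artin generators of $G_i$ into two classes according to the parity of their index. Each class has $(l-1)/2$ elements and generates an abelian group; call these groups $D_i(0)$ and $D_i(1)$. For every $\varepsilon\in\{0,1\}^q$, the product $D(\varepsilon)=D_1(\varepsilon_1)\cdots D_q(\varepsilon_q)$ is conjugate to $T_u$. If $\mathbb E$ denotes the average over $\varepsilon$, the number of orbits of $T_u$ is therefore
\begin{equation}\label{average}
\sum_{x\in X}\mathbb E\,\frac1{|D(\varepsilon)x|}.
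\end{equation}

Fix $x\in X$, and put $G_{<i}=G_1\cdots G_{i-1}$ and $G_{>i}=G_{i+1}\cdots G_q$. Say that $i$ is \emph{left active} if $G_ix\not\subseteq G_{<i}x$, and \emph{right active} if $G_ix\not\subseteq G_{>i}x$.

Let $i$ be left active. Since $G_i$ permutes the orbits of $G_{<i}$, some Artin generator of $G_i$ moves $x$ out of $G_{<i}x$. If $\varepsilon_i$ selects the class of this generator, then the orbit of $x$ under $D_1(\varepsilon_1)\cdots D_i(\varepsilon_i)$ contains at least two orbits of $D_1(\varepsilon_1)\cdots D_{i-1}(\varepsilon_{i-1})$. These orbits have the same size, because all the groups are abelian. So each left active index at least doubles the orbit of $x$ for one of the two values of $\varepsilon_i$, whatever the other coordinates are. If there are $a$ left active indices, we get
$$\mathbb E\,\frac1{|D(\varepsilon)x|}\le(3/4)^a.$$
By symmetry, the same bound holds if $a$ is the number of right active indices.

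Suppose now that some $i$ is neither left nor right active. Given $g,h\in G_i$, we can write $gx=g_1x$ and $hx=h_1x$ with $g_1\in G_{<i}$ and $h_1\in G_{>i}$. Then
$$ghx=gh_1x=h_1g_1x=g_1h_1x=g_1hx=hgx.$$
So all commutators of $G_i$ fix $x$, and $x\in Y$.

It follows that for $x\notin Y$ there are at least $q/2$ left active indices or at least $q/2$ right active ones. The corresponding term of \eqref{average} is thus at most $(3/4)^{q/2}$. The remaining terms are at most one, and \eqref{Y} completes the proof.
\end{proof}

\section{Estimations of the number of subgroups via half twists}\label{estimates}

\begin{definition}
A subgroup $H\le B_n$ has \emph{level at most} $\kappa$ if $E_S^0\subseteq H\subseteq B(S)$ for some set $S$ with $|S|\ge n-\kappa$.
\end{definition}

The following estimate shows that only subgroups of small level matter. The case $\kappa=4$ will be used in Section \ref{sphere}.

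\begin{proposition}\label{level}
Let $n\ge10^5$, $\kappa\in\{3,4\}$ and $N=\binom n\kappa$. All subgroups of index $m$ of $B_n$, with at most $C^m(m!)^{1/(12N)}$ exceptions, have level at most $\kappa$.
\end{proposition}

\begin{proof}
Put $\lambda=\lceil\log_2n\rceil$, and choose
$$q=25\lambda,\qquad l=8\lambda+1,\qquad u=q(l-1)/2.$$
Since $\lambda\ge17$, we have $ql\le2^{\lambda-1}<n$, and so $u\le(n-q)/2\le\lfloor n/2\rfloor-2$. Moreover $(3/4)^{25/2}<2^{-5}$ and $16q\le n$, whence
\begin{equation}\label{numbers}
(3/4)^{q/2}+16\,q\,n\,2^{-l}\le2n^{-5}.
\end{equation}
Note also that $n^{-4}\le1/(12N)$.

Given $H$ of index $m$, let $\mathcal S$ be the family of the maximal sets, among those of cardinality at least $l$ absorbed by $H$. The image $\bar H\le\Sym(n)$ permutes $\mathcal S$. By Proposition \ref{union}, two members of $\mathcal S$ share at most one element, so $|\mathcal S|\le n^2$. We distinguish three cases.

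\smallskip
\emph{Case 1: $\mathcal S$ is empty.} We count the corresponding transitive actions on $\{1,\dots,m\}$. By Theorem \ref{orbits} and \eqref{numbers}, in each of them $T_u$ has at most $2n^{-5}m$ orbits.

The $\lfloor n/2\rfloor$ generators of odd index commute with each other. By Lemma \ref{count}(b), their images can be chosen in at most $C^mm!$ ways. A generator $\sigma_{2i}$ commutes with all of them but at most two. The remaining ones generate a group which contains a conjugate of $T_u$, and which therefore has at most $2n^{-5}m$ orbits. The image of $\sigma_{2i}$ is determined by its value at one point of each of these orbits, so it can be chosen in at most $m^{2n^{-5}m}$ ways.

There are at most $n/2$ generators of even index. After dividing by $(m-1)!$, the number of subgroups in this case is at most
$$m\,C^m\,m^{n^{-4}m}\le C^m(m!)^{1/(12N)}.$$

\smallskip
\emph{Case 2: $\mathcal S$ has at least two members.} Any $S\in\mathcal S$ then satisfies $l\le|S|\le n-l+1$. Since $n/(l-1)\ge4$, the orbit of $S$ under $\Sym(n)$ has at least
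$$\binom n{l-1}\ge4^{l-1}\ge n^{16}$$
elements, whereas its orbit under $\bar H$ has at most $n^2$. Hence $\bar H$ has index at least $n^{14}$ in $\Sym(n)$.

The preimage of $\bar H$ in $B_n$ contains $H$, and it is generated by at most $\binom n2+\log_2n!\le n^2$ elements. There are finitely many possibilities for $\bar H$. By Lemma \ref{count}(a), this case contributes at most $C^m(m!)^{n^{-12}}$ subgroups.

\smallskip
\emph{Case 3: $\mathcal S=\{S\}$.} Now $E_S^0\subseteq H\subseteq B(S)$. If $H$ does not have level at most $\kappa$, then $l\le|S|\le n-\kappa-1$. So the index of $B(S)$ in $B_n$ is at least
$$\binom n{\kappa+1}=\frac{n-\kappa}{\kappa+1}\,N\ge48N.$$
By Remark \ref{five} and Lemma \ref{count}(a), each of the finitely many sets $S$ contributes at most $m(m!)^{4/(48N)}$ subgroups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{level}, to prove the first statement it suffices to count the non-modular subgroups $H$ of index $m$ with $E_S^0\subseteq H\subseteq B(S)$, for a fixed set $S$ with $k=n-|S|\le3$. They correspond to subgroups of index $m/\binom nk$ of $Q=B(S)/E_S^0$. By Proposition \ref{generators}, $\varphi_S$ induces a surjection $Q\to B_k$ with polycyclic kernel.

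If $k\le2$, then $Q$ is polycyclic, and Lemma \ref{count}(b) gives the bound $C^m$.

If $k=3$, recall that $\PSL$ is the quotient of $B_3$ by its infinite cyclic centre. Hence the kernel $A$ of $Q\to\PSL$ is polycyclic. If $H/E_S^0$ contains $A$, then $H$ is modular. By Lemma \ref{count}(c), the number of the remaining subgroups is at most $C^m((m/N)!)^{1/12}\le C^m(m!)^{1/(12N)}$. This proves the first statement.

A modular subgroup $H$ determines the set $S$ of deleted strands, which is the only orbit of $\bar H$ with more than three elements. So there are exactly $N\,a_r(\PSL)$ modular subgroups of index $Nr$, and none whose index is not a multiple of $N$. By Theorem \ref{newman}, for $m=Nr$ their number is $(m!)^{1/(6N)}e^{O(m)}$. This exceeds by a superexponential factor the number of all non-modular subgroups of index less than $m+N$. The remaining statements follow, since $6N=n(n-1)(n-2)$.
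\end{proof}

\begin{example}\label{small}
The assignment $\sigma_1,\sigma_3\mapsto\sigma_1$, $\sigma_2\mapsto\sigma_2$ defines a surjection $B_4\to B_3$. Hence the stabilizer of four punctures also maps onto $\PSL$, and $\alpha(B_n)\ge1/(6\binom n4)$ for $n\ge4$. For $n=4,5,6$ this exceeds $1/(6\binom n3)$, so the formula of Theorem \ref{main} fails for these values.
\end{example}

\section{From braids to mapping classes of the sphere}\label{sphere}

Let $M_n$ be the mapping class group of the oriented sphere with $n$ marked points, which may be permuted. Capping off the disc gives a surjection $B_n\to M_n$ whose kernel lies in $P_n$. We denote by $M(S)$ the image of $B(S)$.

If $k=n-|S|\ge3$, forgetting the points of $S$ gives a surjection $M(S)\to M_k$. By the Birman exact sequence (\cite[Theorem 9.1]{FM}), its kernel is the braid group on $|S|$ strands of the sphere with $k$ punctures. This is the image of $\Lambda_S$, since any braid can be pushed off the capping disc. The group $M_3$ is finite, while $M_4\cong(\Z/2)^2\rtimes\PSL$ (\cite[Proposition 2.7]{FM}). Thus the modular group now arises from four points.

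\begin{definition}
A subgroup of $M_n$ is \emph{modular} if, for some $S$ with $|S|=n-4$, it is the preimage of a finite index subgroup under the composition $M(S)\to M_4\to\PSL$.
\end{definition}

\begin{theorem}
Let $n\ge10^5$ and $N=\binom n4$. For every $m$, at most $C^m(m!)^{1/(12N)}$ subgroups of index $m$ of $M_n$ are not modular. Consequently, $a_{Nr}(M_n)\sim N\,a_r(\PSL)$ as $r\to\infty$, and
$$\alpha(M_n)=\frac4{n(n-1)(n-2)(n-3)}.$$
\end{theorem}

\begin{proof}
Apply Proposition \ref{level}, with $\kappa=4$, to the preimages in $B_n$ of the subgroups of $M_n$. We are left with the subgroups of $M(S)$ which contain the image of $E_S^0$, where $k=n-|S|\le4$. Let $Q$ be the quotient of $M(S)$ by this image.

For $k\le2$, the group $Q$ is a quotient of the polycyclic group $B(S)/E_S^0$. For $k=3,4$, it maps onto $M_k$, and the kernel is a quotient of the polycyclic group $\Lambda_S/E_S^0$. Hence $Q$ is polycyclic-by-finite if $k\le3$, and it maps onto $\PSL$ with polycyclic kernel if $k=4$. Parts (b) and (c) of Lemma \ref{count} give the first statement.

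As before, a modular subgroup determines $S$. So there are exactly $N\,a_r(\PSL)$ modular subgroups of index $Nr$, and none of any other index. Theorem \ref{newman} gives the remaining statements.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Artin} E. Artin, \emph{Braids and permutations}, Ann. of Math. 48 (1947), 643--649.

\bibitem{BPR} H. Baik, B. Petri and J. Raimbault, \emph{Subgroup growth of right-angled Artin and Coxeter groups}, J. London Math. Soc. 101 (2020), 556--588.

\bibitem{BP} E. Baker and B. Petri, \emph{Statistics of finite degree covers of torus knot complements}, Ann. H. Lebesgue 6 (2023).

\bibitem{CKLP} A. Chudnovsky, K. Kordek, Q. Li and C. Partin, \emph{Finite quotients of braid groups}, Geom. Dedicata 207 (2020), 409--416.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Gab} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000), 41--98.

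\bibitem{Hall} M. Hall, \emph{Subgroups of finite index in free groups}, Canad. J. Math. 1 (1949), 187--190.

\bibitem{KM} K. Kordek and D. Margalit, \emph{Homomorphisms of commutator subgroups of braid groups}, Bull. London Math. Soc. 54 (2022), 95--111.

\bibitem{Lam} S. Lambropoulou, \emph{Braid structures in knot complements, handlebodies and 3-manifolds}, in: Knots in Hellas '98, World Scientific, 2000, 274--289.

\bibitem{LiSh} M. W. Liebeck and A. Shalev, \emph{Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks}, J. Algebra 276 (2004), 552--601.

\bibitem{Lin} V. Lin, \emph{Braids and permutations}, arXiv:math/0404528.

\bibitem{LS} A. Lubotzky and D. Segal, \emph{Subgroup growth}, Progress in Mathematics 212, Birkh\"auser, 2003.

\bibitem{Muller} T. M\"uller, \emph{Subgroup growth of free products}, Invent. Math. 126 (1996), 111--131.

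\bibitem{MP} T. M\"uller and J.-C. Puchta, \emph{Character theory of symmetric groups and subgroup growth of surface groups}, J. London Math. Soc. 66 (2002), 623--640.

\bibitem{Newman} M. Newman, \emph{Asymptotic formulas related to free products of cyclic groups}, Math. Comp. 30 (1976), 838--846.

\bibitem{QZ} Y. Qiu and Y. Zhou, \emph{Finite presentations for spherical/braid twist groups from decorated marked surfaces}, J. Topol. 12 (2019), 412--441.

\end{thebibliography}

\end{document}
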